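\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\Om}{\Omega}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\bn}{\mathbf n}
\newcommand{\pd}{\partial}
\newcommand{\e}{\mathrm e}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator\Div{div}
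\DeclareMathOperator\rot{curl}
\DeclareMathOperator\tr{tr}

\begin{document}

\title{Ergodic steady solutions of the Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct analytic solid tori in Euclidean space, of any knot type, that carry a steady solution of the incompressible Euler equation which is tangent to the boundary and whose flow is ergodic, and in fact Bernoulli. In a solid torus with three tubes removed, we obtain solutions whose ergodicity survives all small perturbations of the field and of the domain.
\end{abstract}
\maketitle

\section{Introduction}\label{S.intro}

A steady motion of an ideal fluid in a smooth bounded domain $\Om\subset\RR^3$ is described by a solution of the stationary Euler equation
\[
u\wedge\rot u=\nabla B\,,\qquad \Div u=0\,,\qquad u\cdot\bn|_{\pd\Om}=0\,,
\]
where $\bn$ is the outer normal. The flow of $u$ preserves the volume, and its orbits are the {\em stream lines}. The function $B$ is a first integral, and Arnold~\cite{Ar65} proved that, in the analytic case, almost all of $\Om$ is filled by invariant tori and cylinders unless $B$ is constant. This leaves room for complicated dynamics in the {\em Beltrami fields}, by which we mean the divergence-free fields tangent to $\pd\Om$ such that
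\[
\rot u=\la u
\]
for a constant $\la$. We allow $\la=0$.

Arnold suggested that the stream lines of Beltrami fields should be as intricate as the orbits of celestial mechanics. Computations on the ABC flows, beginning with those of H\'enon~\cite{He66,Do86}, do show stream lines that seem to fill three-dimensional regions (see~\cite[Chapter II]{AK98}). This raises the problem of whether a smooth steady Euler flow in a Euclidean domain can be ergodic, or at least have nonzero Lyapunov exponents on a bounded invariant set of positive volume. As far as we know, even the weaker question has remained open.

The known examples of ergodic behavior give up one of the requirements. If the metric can be adapted to the field, then every Reeb field is a steady solution~\cite{EG00}, and this includes Anosov geodesic flows. Convex integration yields weak solutions on the flat torus that are conjugate to a given divergence-free field, but they are only H\"older continuous~\cite{EPP25}. MacKay's mixing flow in a Euclidean domain~\cite{Ma08} is not required to solve the Euler equation.

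For smooth solutions in Euclidean space, the main tool is the method that Enciso and Peralta-Salas introduced to realize any link as a set of stream lines~\cite{EP12}. One first designs a configuration of orbits that is robust under perturbations, and then reaches it by approximation with exact Beltrami fields. This has produced knotted invariant tori~\cite{EP15}, horseshoes~\cite{EPR23} and, in the work of Berger, Florio and Peralta-Salas~\cite{BFP23}, fields whose renormalized return maps approximate every area-preserving diffeomorphism of the disk. The last authors obtain unions of horseshoes of Hausdorff dimension~$3$. However, these sets have zero volume.

In this paper we show that the same principle can be made to govern almost every stream line, which solves the problem in its stronger form. Recall that a flow is {\em Bernoulli}\/ if its time-one map is measurably isomorphic to a Bernoulli shift. Such a flow is ergodic and mixing, and has positive entropy.

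\begin{theorem}\label{T.main}
Let $L\subset\RR^3$ be a smooth knot and let $\la\in\RR$. Any neighborhood of $L$ contains a solid torus $\Om$ with analytic boundary, isotopic to a tubular neighborhood of $L$, in which there is a Beltrami field $u$ with $\rot u=\la u$ whose flow is Bernoulli with respect to the volume. The field is analytic and nonvanishing in $\overline\Om$, and has a positive Lyapunov exponent almost everywhere.
\end{theorem}

In particular, almost every stream line is dense and equidistributed in $\Om$. To obtain this solid torus we adjust sixteen parameters. With a little more topology, ergodicity requires no adjustment at all:

\begin{theorem}\label{T.stable}
For any $\la\in\RR$ there is a smooth domain $\Om\subset\RR^3$, obtained by removing three tubes from a solid torus, and a nonvanishing Beltrami field $u$ in $\Om$ with $\rot u=\la u$ that has the following property. Every smooth divergence-free field that is tangent to $\pd\Om$ and sufficiently $C^2$-close to $u$ is ergodic and has positive entropy with respect to the volume. Moreover, every domain sufficiently $C^\infty$-close to $\Om$ carries a Beltrami field with the same constant and the same property.
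\end{theorem}

Section~\ref{S.strategy} outlines the argument and indicates the origin of its ingredients. Both theorems are derived in Section~\ref{S.proof} from auxiliary results that are established in Sections~\ref{S.thin}--\ref{S.ergodic}. Section~\ref{S.examples} contains some consequences.

We stress that the domain is part of the construction. Our results do not decide whether there is chaos on a set of positive volume for the ABC flows, or on a bounded set for some Beltrami field defined in all of $\RR^3$ (cf.\ Remark~\ref{R.global}).

\section{Strategy of proof}\label{S.strategy}

The domain will be a thin tube around the knot whose cross section changes shape along the tube. The wall thus supplies the freedom that in~\cite{EP12} comes from Cauchy data on a surface. We will show that, by choosing the wall, one can bring the return map of the Beltrami field close to any area-preserving diffeomorphism of the cross section. It then suffices to find a diffeomorphism whose ergodicity is not destroyed by the error.

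There are two difficulties. The first is that the transverse velocity in a thin tube has constant vorticity, so it is determined by its boundary values, whereas a general area-preserving isotopy has an arbitrary stream function. The second is that ergodicity is very fragile in dimension two, because a small perturbation tends to create elliptic periodic points surrounded by invariant circles. The proof has five steps:

\begin{enumerate}
\item In Step~1 we compute the limit of a Beltrami field as the tube shrinks. Thin tubes of circular section were analyzed in~\cite{EP15}, where the dynamics turns out to be nearly integrable. Here the section is arbitrary.

\item In Step~2 we approximate any area-preserving isotopy by flows of global solutions of the limit equations. These solutions oscillate rapidly along the tube, and their Lie brackets produce the missing directions. This use of brackets is standard in control theory~\cite{KJ87} and in complex analysis~\cite{AL92}. Stirring by moving walls and Lagrangian control by potential flows are studied in~\cite{BAS00} and~\cite{GH10}, respectively.

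\item In Step~3 we construct the model maps from a hyperbolic automorphism of the torus, viewed on a sphere with four singular points. Each of these points is either slowed down, as in Katok's example~\cite{Ka79}, or blown up to a boundary circle, as in~\cite{AP09,BT19}. That slowed-down maps can be stable under perturbations which fix a finite jet is due to Gerber~\cite{Ge85}, and that blow-ups are $C^2$-robustly transitive is due to Arroyo and Pujals~\cite{AP09}. We prove the version that we need using quadratic forms, in the manner of Lewowicz~\cite{Le80}.

\item In Step~4 we deduce the ergodic properties of the perturbed maps from Pesin theory and the Hopf argument (compare~\cite{Ka94}).

\item In Step~5 we combine these results. A degree argument takes care of the finitely many conditions that must hold exactly.
\end{enumerate}

\section{Proof of the main theorems}\label{S.proof}

We fix the knot $L$ and the constant $\la$. We identify $\RR^2$ with $\mathbb C$ and write $\DD$ for the closed unit disk. All diffeomorphisms are smooth up to the boundary and preserve the orientation.

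\subsubsection*{Step 1 (Beltrami fields in thin tubes)}

Let us call a smooth field $v$ on $\overline\Om$ {\em solenoidal}\/ if it is divergence-free and tangent to $\pd\Om$. Its {\em fluxes}\/ are its integrals across the surfaces with boundary on $\pd\Om$, or equivalently the class of $i_v\vol$ in $H^2(\overline\Om,\pd\Om)$. Let $R(\Om)$ be the radius of a ball with the same volume as $\Om$.

\begin{lemma}\label{L.exist}
Suppose that $|\la|R(\Om)<\frac12$. For each solenoidal field $v$ there is a unique Beltrami field $u$ with constant $\la$ and the same fluxes as $v$. If $\rot v-\la v=\rot w$, then $\|u-v\|_{L^2}\le2\|w\|_{L^2}$. For fixed fluxes, $u$ depends continuously on $\Om$ in the $C^\infty$ topology.
\end{lemma}

Let $\ga(s)$ be an arc-length parametrization of $L$, of period $\ell$. Take a parallel normal frame, that is, a positive orthonormal basis $(\ga',e_1,e_2)$ with $e_j'=-\ka_j\ga'$, and put $\ka:=(\ka_1,\ka_2)$. The map
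\[
X_\ep(s,y):=\ga(s)+\ep\big(y_1e_1(s)+y_2e_2(s)\big)
\]
satisfies $X_\ep(s+\ell,y)=X_\ep(s,\e^{i\vt}y)$ for some angle $\vt$.

\begin{definition}
A {\em profile}\/ is a smooth family $(D_s)_{s\in\RR}$ of compact connected planar domains with smooth boundary such that $\e^{i\vt}D_{s+\ell}=D_s$, each boundary curve returning to itself after one period. For small $\ep$, its {\em tube}\/ $\Om_\ep$ is the interior of $\{X_\ep(s,y):y\in D_s\}$.
\end{definition}

Given a profile, let $|D_s|$ be the area of $D_s$ and let $v_\bn$ be the outward normal velocity of $\pd D_s$. Denote the inner boundary curves, if any, by $C_s^j$. They are oriented counterclockwise, and $A_j$ is the area enclosed by $C_0^j$. There is a unique field $V_s$ in $D_s$ such that
\begin{equation}\label{V}
\Div V_s=\pd_s\log|D_s|\,,\quad \rot V_s=\la\,,\quad V_s\cdot\bn=v_\bn\,,\quad \oint_{C_s^j}V_s\cdot dy=\la A_j\frac{|D_s|}{|D_0|}\,.
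\end{equation}
Integrating $dy/ds=V_s(y)$ we get diffeomorphisms $\phi_s:D_0\to D_s$, which we call the {\em transport}\/ of the profile.

\begin{theorem}\label{T.thin}
Fix a profile and an integer $r\ge2$. For small $\ep$ there is a Beltrami field $u_\ep$ in $\Om_\ep$, with constant $\la$, that is transverse to the closed cross sections and has flux $\ep^2|D_0|$ across them. As $\ep\to0$, its first return map to $D_0$ converges in $C^r$ to $\e^{i\vt}\phi_\ell$, and its return time $T_\ep$ satisfies
\begin{equation}\label{time}
\frac1\ep\bigg(\frac{T_\ep(y)}{T_\ep(y')}-1\bigg)\longrightarrow-2\,\frac{\int_0^\ell\ka\cdot\big(\phi_s(y)-\phi_s(y')\big)\,|D_s|\,ds}{\int_0^\ell|D_s|\,ds}
\end{equation}
uniformly in $y,y'\in D_0$. The convergence is uniform if the profile depends smoothly on a parameter in a closed ball.
\end{theorem}

These two results are proved in Section~\ref{S.thin}. Note that the return map preserves a smooth area form, namely the restriction of $i_{u_\ep}\vol$ to the section.

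\subsubsection*{Step 2 (Approximation by flows of global solutions)}

The next theorem, proved in Section~\ref{S.approx}, says that the transport can be prescribed up to a small error. Let $D$ be either $\DD$ or the complement in $\DD$ of finitely many smooth open disks whose closures are disjoint and do not meet $\pd\DD$.

\begin{theorem}\label{T.approx}
Let $\Psi_s$, $0\le s\le\ell$, be a smooth isotopy of area-preserving diffeomorphisms of $\DD$ that starts at the identity and is constant near $s=0$ and near $s=\ell$. Put $\Phi_s:=\e^{i\la s/2}\Psi_s$, and suppose that $\e^{i\vt}\Phi_\ell$ maps each component of $\pd D$ to itself. Then there is a sequence of profiles with $D_0=D$ whose transports converge to $\Phi_s$ in $C^\infty(D)$, uniformly in $s\in[0,\ell]$.

If the isotopy depends smoothly on a parameter in a closed ball, and is constant on fixed neighborhoods of the endpoints, then the profiles can be chosen smooth in the parameter and the convergence is uniform.
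\end{theorem}

\subsubsection*{Step 3 (Construction of robust models)}

Let $S$ be the quotient of $\RR^2\setminus\frac12\ZZ^2$ by the maps $x\mapsto\pm x+k$, $k\in\ZZ^2$. It is a sphere with four punctures, endowed with a flat metric. We use orthonormal coordinates $(x_1,x_2)$ in which the symmetric matrix
\[
A:=\begin{pmatrix}5&2\\2&1\end{pmatrix}
\]
becomes $\operatorname{diag}(\e^\mu,\e^{-\mu})$, with $\mu>0$. The flat norm $|\xi|$ and the quadratic forms
\[
Q_\si(\xi):=\si\xi_1^2-\xi_2^2
\]
are well defined on the tangent bundle of $S$.

We shall consider a domain $D$ as in Step~2 and a finite set $Z$ of interior points of $D$ in two cases:
\begin{enumerate}
\item[(I)] $D=\DD$ and $Z$ consists of three points.
\item[(II)] $D$ has three holes and $Z$ is empty.
\end{enumerate}
In both cases we write $U:=D\setminus(\pd D\cup Z)$.

\begin{lemma}\label{L.model}
In each case one can choose $D$, $Z$, an identification of $U$ with $S$ by a diffeomorphism, and an area-preserving diffeomorphism $F$ of $\DD$ as follows. The map $F$ preserves each component of $\pd D$, has two hyperbolic fixed points $q_1,q_2\in U$, and $f=F$ satisfies
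\begin{equation}\label{jet}
f(z)=z\quad\text{and}\quad Df(z)=I\qquad\text{for all }z\in Z\,.
\end{equation}
Furthermore, there are constants $c>0$ and $\si_0\in(0,1)$, a continuous function $\psi:U\to(0,1]$ and a $C^2$-open neighborhood $\cU$ of $F|_D$ among the diffeomorphisms of $D$ such that every $f\in\cU$ obeying~\eqref{jet} satisfies
\begin{equation}\label{cone}
Q_\si(Df\,\xi)-Q_\si(\xi)\ge c\,\psi(x)\,|\xi|^2
\end{equation}
for all $x\in U$, $\xi\in T_xU$ and $\si\in\{\si_0,1\}$.
\end{lemma}

The proof is in Section~\ref{S.model}. We take $\cU$ so small that the fixed points have continuations $q_1(f),q_2(f)\in U$ depending continuously on $f\in\cU$.

\subsubsection*{Step 4 (Stability of the ergodic properties)}

The following result, proved in Section~\ref{S.ergodic}, plays the part that the persistence of hyperbolic periodic orbits plays in~\cite{EP12}.

\begin{theorem}\label{T.ergodic}
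Suppose that $f\in\cU$ satisfies~\eqref{jet} and preserves a smooth area form on $D$. Then $f$ is ergodic and has nonzero Lyapunov exponents. If $T$ is a smooth positive function on $D$ and $T(q_1(f))/T(q_2(f))$ is irrational, then the suspension flow of $f$ with roof function $T$ is Bernoulli.
\end{theorem}

\subsubsection*{Step 5 (Construction of the ergodic Beltrami fields)}

By the theorems of Smale and Moser, the group of area-preserving diffeomorphisms of $\DD$ is connected by smooth paths. In either case of Step~3 we can therefore fix an isotopy $\Psi_s$ as in Theorem~\ref{T.approx} with $\e^{i\vt}\Phi_\ell=F$.

Consider first case (II). Theorems~\ref{T.approx} and~\ref{T.thin} provide a tube $\Om$, with $|\la|R(\Om)<\frac12$, and a Beltrami field $u$ whose return map lies in $\cU$. The return map of any solenoidal field that is $C^2$-close to $u$ is also in $\cU$, and it preserves a smooth area form. Condition~\eqref{jet} is void, so Theorem~\ref{T.ergodic} shows that the field is ergodic and has a positive exponent. Its entropy is positive by Pesin's formula~\cite{Pe77}. By Lemma~\ref{L.exist}, the same argument applies in nearby domains, once their cross section is identified with $D$ by a diffeomorphism close to the identity. This proves Theorem~\ref{T.stable}.

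In case (I) we must also enforce~\eqref{jet} and the irrationality condition. Set
\[
\cJ(f):=\Big(f(z)-z,\ Df(z)-\tfrac12\big(\tr Df(z)\big)I\Big)_{z\in Z}\in\big(\RR^2\times\mathfrak{sl}_2(\RR)\big)^3=\RR^{15}\,.
\]
If $f$ preserves some area form, then $\det Df=1$ at its fixed points. Hence, after shrinking $\cU$, the equation $\cJ(f)=0$ implies~\eqref{jet} for all such $f\in\cU$.

Choose divergence-free fields $Y_{\al'}$, supported in the open disk and linear in $\al'\in\RR^{15}$, such that $(Y_{\al'}(z),DY_{\al'}(z))_{z\in Z}=\al'$. Let $G_{\al'}$ be their time-one maps. Next pick $s_0\in(0,\ell)$ with $\ka(s_0)\ne0$. Let $K_t$ be the flow of a divergence-free field, supported in the open disk, that equals $\e^{-i\la s_0/2}\ka(s_0)$ near $\Psi_{s_0}(q_1)$ and vanishes near $\Psi_{s_0}(q_2)$. For $\al=(\al',\al_0)\in\RR^{16}$ we define
\[
\Psi_s^\al:=K_{\al_0\chi(s)}\circ\Psi_s\circ G_{b(s)\al'}\,,\qquad\Phi_s^\al:=\e^{i\la s/2}\Psi_s^\al\,.
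\]
Here $\chi\ge0$ is a bump function with small support around $s_0$, and the smooth function $b$ equals $0$ near $s=0$ and $1$ near $s=\ell$. Then $\e^{i\vt}\Phi_\ell^\al=F\circ G_{\al'}=:F_\al$. Consider the map
\[
\Theta(\al):=\bigg(\cJ(F_\al),\ -\frac2\ell\int_0^\ell\ka\cdot\Big(\Phi_s^\al\big(q_1(F_\al)\big)-\Phi_s^\al\big(q_2(F_\al)\big)\Big)\,ds\bigg)\,.
\]
At $\al=0$, the variations of $F_\al(z)$ and $DF_\al(z)$ in the direction $\al'$ are $Y_{\al'}(z)$ and $DY_{\al'}(z)+D^2F(z)Y_{\al'}(z)$. Thus the differential of $\al'\mapsto\cJ(F_\al)$ is invertible. Moreover, $\cJ(F_\al)$ does not depend on $\al_0$, while the $\al_0$-derivative of the last component of $\Theta$ is
\[
-\frac2\ell\int_0^\ell\chi(s)\,\ka(s)\cdot\e^{i\la(s-s_0)/2}\ka(s_0)\,ds\ne0\,.
\]
It follows that $\Theta$ maps a small closed ball $\mathcal B$ centered at $0$ diffeomorphically onto a neighborhood of $\Theta(0)=(0,m_0)$. We may assume that $F_\al\in\cU$ for all $\al\in\mathcal B$.

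We now apply Theorem~\ref{T.approx} to the family $\Psi^\al_s$, and then Theorem~\ref{T.thin} to the resulting profiles. This gives solid tori $\Om^\al$ and Beltrami fields $u^\al$, with return maps $f_\al$ and return times $T_\al$. A solid torus has only one flux, so these objects are continuous in $\al$ by Lemma~\ref{L.exist}. As the approximation in Theorem~\ref{T.approx} improves, $|D_s|$ tends uniformly to $|\DD|$. Therefore, if this approximation is fine enough and $\ep$ is then taken small enough, all the maps $f_\al$ belong to $\cU$ and the continuous map
\[
\widetilde\Theta(\al):=\bigg(\cJ(f_\al),\ \frac1\ep\Big(\frac{T_\al(q_1(f_\al))}{T_\al(q_2(f_\al))}-1\Big)\bigg)
\]
is as close to $\Theta$ on $\mathcal B$ as we please.

With $\ep$ fixed, we make the boundaries analytic. Write $\Om^\al=\{\zeta_\al>0\}$ for a smooth family of functions that have $0$ as a regular value and equal $-1$ outside a bounded set, and convolve $\zeta_\al$ with a narrow Gaussian. The new domains are analytic, continuous in $\al$ and arbitrarily $C^\infty$-close to the old ones. We identify their sections $\{s=0\}$ with $\DD$ by diffeomorphisms that are close to the identity and continuous in $\al$. By Lemma~\ref{L.exist}, the conclusions of the previous paragraph remain valid, and we keep the same notation.

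By Brouwer degree theory, the image of $\widetilde\Theta$ contains a neighborhood of $(0,m_0)$. Choose $\al$ such that $\widetilde\Theta(\al)=(0,m)$ with $1+\ep m$ irrational. Then $f_\al$ and $T_\al$ satisfy all the hypotheses of Theorem~\ref{T.ergodic}. The flow of $u^\al$, with the volume as invariant measure, is the suspension of $f_\al$ with roof $T_\al$, so it is Bernoulli and has a positive exponent. Finally, $u=u^\al$ solves the elliptic boundary value problem
\[
\Delta u+\la^2u=0\,,\qquad u\cdot\bn=0\,,\qquad\bn\wedge(\rot u-\la u)=0
\]
in an analytic domain, so it is analytic up to the boundary~\cite[Chapter 6]{Mo66}. This proves Theorem~\ref{T.main}.

\section{Proofs of Lemma~\ref{L.exist} and Theorem~\ref{T.thin}}\label{S.thin}

We use the standard Hodge theory of manifolds with boundary and the elliptic estimates for the div-curl system, for which we refer to~\cite{Sc95}.

\begin{proof}[Proof of Lemma~\ref{L.exist}]
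Let $\cK\subset L^2(\Om)$ be the orthogonal complement of the curl-free fields. It consists of the divergence-free fields that are tangent to the boundary and have zero fluxes. The orthogonal projection $P$ onto $\cK$ satisfies $\rot Pw=\rot w$.

If $e$ is divergence-free and tangent to the boundary, its extension by zero is divergence-free. Hence the Biot--Savart integral
\[
\mathrm{BS}\,e(x):=\frac1{4\pi}\int_\Om\frac{e(x')\wedge(x-x')}{|x-x'|^3}\,dx'
\]
satisfies $\rot\mathrm{BS}\,e=e$. Since $\int_\Om|x-x'|^{-2}dx'\le4\pi R(\Om)$, Schur's test shows that $\mathrm{BS}$ has norm at most $R(\Om)$ on $L^2(\Om)$ (cf.~\cite{CDG01}).

In particular, $\rot v-\la v$ is always of the form $\rot w$. For $e\in\cK$, the field $u=v-e$ satisfies $\rot u=\la u$ if and only if
\[
e=Pw+\la P\,\mathrm{BS}\,e\,.
\]
This equation has a unique solution, and $\|e\|_{L^2}\le2\|w\|_{L^2}$. The solution is smooth by elliptic regularity, which also gives
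\begin{equation}\label{elliptic}
\|e\|_{H^{k+1}}\le C_k\big(\|\rot e\|_{H^k}+\|e\|_{L^2}\big)\,.
\end{equation}

To prove continuity, let $g$ be a diffeomorphism close to the identity, and define a solenoidal field $v$ in $g(\Om)$ by $i_v\vol=g_*(i_u\vol)$. As $g\to\id$, the field $\rot v-\la v$ tends to zero in $C^\infty$. On a fixed compact manifold with boundary, an exact form has a primitive whose $L^2$ norm is controlled by its own, so we can take $w\to0$ in $L^2$. The constants in~\eqref{elliptic} are locally uniform in the domain, and hence $e\to0$ in $C^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.thin}]
In the coordinates $(s,y)$ the closed tube is a compact manifold $M$ that does not depend on $\ep$, and the Euclidean metric is
\[
a^2ds^2+\ep^2|dy|^2\,,\qquad a:=1-\ep\,\ka(s)\cdot y\,.
\]
Write a vector field as $u=a^{-1}(p\,\pd_s+W)$, with $W$ a planar field. Its dual $1$-form and its flux form are
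\[
\beta=ap\,ds+\ep^2a^{-1}W\cdot dy\,,\qquad i_u\vol=\ep^2\big(p\,dy_1\wedge dy_2-ds\wedge(iW\cdot dy)\big)\,.
\]
The equation $\rot u=\la u$ means that $d\beta=\la\,i_u\vol$. With $\nabla$, $\Div$ and $\rot$ acting on the variable $y$, it reads
\begin{align}
\nabla(ap)&=\ep^2\Gamma\,,\qquad\text{where }\ \Gamma:=\pd_s(W/a)+\la\,iW\,,\label{E1}\\
\rot(W/a)&=\la p\,.\label{E2}
\end{align}
The field is solenoidal when
\begin{equation}\label{E3}
\pd_sp+\Div W=0\ \text{ in }D_s\,,\qquad W\cdot\bn=p\,v_\bn\ \text{ on }\pd D_s\,.
\end{equation}
We add the normalizations
\begin{equation}\label{E4}
\int_{D_s}p\,dy=|D_0|\,,\qquad\oint_{C_s^j}a^{-1}W\cdot dy=\la A_j\,.
\end{equation}

We first solve \eqref{E1}--\eqref{E4} in formal series $p=\sum\ep^kp_k$, $W=\sum\ep^kW_k$. At order zero the solution is $p_0=|D_0|/|D_s|$ and $W_0=p_0V_s$, by~\eqref{V}. Suppose that the equations hold up to order $k-1$. Up to that order we have
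\[
\rot\Gamma=\la(\pd_sp+\Div W)=0\,.
\]
Likewise, if $C_s$ is an inner curve oriented as a part of $\pd D_s$, and $dl$ is its length element,
\[
0=\frac d{ds}\oint_{C_s}\frac Wa\cdot dy=\oint_{C_s}\pd_s\Big(\frac Wa\Big)\cdot dy+\oint_{C_s}\la p\,v_\bn\,dl=\oint_{C_s}\Gamma\cdot dy\,,
\]
because $p\,v_\bn\,dl=W\cdot\bn\,dl=iW\cdot dy$. So the known coefficients of $\Gamma$ are gradients. Consequently \eqref{E1} determines $p_k$ up to a function of $s$, which is fixed by the first condition in~\eqref{E4}. The remaining equations prescribe the curl, the divergence, the normal component and the inner circulations of $W_k$. The only compatibility condition for this planar problem is
\[
\int_{D_s}\pd_sp_k\,dy+\int_{\pd D_s}p_k\,v_\bn\,dl=0\,,
\]
and it holds since the left hand side is the derivative of $\int_{D_s}p_k\,dy$. Thus $p_k$ and $W_k$ exist, are smooth and are unique. By uniqueness they respect the identification of $(s+\ell,y)$ with $(s,\e^{i\vt}y)$.

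Let $v$ be the field obtained by truncating both series at order $N$. It is exactly solenoidal, because \eqref{E3} does not contain $\ep$, and it has the required flux. The corresponding $2$-form $d\beta-\la\,i_v\vol$ is exact and is $O(\ep^N)$ in every $C^k(M)$, so it has a primitive that is $O(\ep^N)$ in $L^2(M)$. Since $R(\Om_\ep)\to0$, Lemma~\ref{L.exist} yields a Beltrami field $u_\ep=v-e$ with $\|e\|_{L^2}=O(\ep^{N-n_0})$, where $n_0$ does not depend on $N$.

The dilated domains $\ep^{-1}\Om_\ep$ have uniformly smooth boundaries, so the estimate~\eqref{elliptic} and the Sobolev inequalities hold there with constants independent of $\ep$. We apply them repeatedly, using that $\rot e=\la e+(\rot v-\la v)$ in $\Om_\ep$. Each change of scale costs a fixed power of $\ep$, and we get $\|e\|_{C^r(M)}=O(\ep^{N-n_r})$ with $n_r$ independent of $N$. Choose $N$ so that this is $O(\ep^2)$. Then
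\[
u_\ep=p_0\,(\pd_s+V_s)+O(\ep)\quad\text{in }C^r(M)\,,
\]
which gives the transversality and the convergence of the return maps.

The terms of orders $0$ and $1$ in~\eqref{E1} show that the field $u_\ep$ has $ap=c_\ep(s)+O(\ep^2)$, with $c_\ep=p_0+O(\ep)$. If $y(s)=\phi_s(y)+O(\ep)$ is the stream line starting at $y$, it follows that
\[
T_\ep(y)=\int_0^\ell\frac{a^2}{ap}\,ds=\int_0^\ell\frac{ds}{c_\ep}-2\ep\int_0^\ell\frac{\ka\cdot\phi_s(y)}{p_0}\,ds+O(\ep^2)\,.
\]
This implies~\eqref{time}. All the estimates are uniform in smooth compact families of profiles.
\end{proof}

\section{Proof of Theorem~\ref{T.approx}}\label{S.approx}

The isotopy $\Phi_s$ is generated by a field $V^0+i\nabla H_s$, where $V^0(y):=i\la y/2$ and the smooth function $H_s$ vanishes for $s$ near $0$ and $\ell$. We extend $H_s$ to the square $[-2,2]^2$ and approximate it in $C^\infty$ by its Bernstein polynomials in $y$. Let $\widetilde H_s$ be one of them. Its coefficients are smooth in $s$ and vanish near the endpoints, and the flow of $V^0+i\nabla\widetilde H_s$ is as close to $\Phi_s$ on $\DD$ as we wish.

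In terms of the complex variable $y$, the Poisson bracket satisfies
\[
\{y^{j+1},\bar y^{k+1}\}=-2i(j+1)(k+1)\,y^j\bar y^k\,.
\]
Taking real and imaginary parts, we see that every real polynomial is a linear combination of brackets of real harmonic polynomials. Therefore
\[
i\nabla\widetilde H_s=\sum_{j=1}^mc_j(s)\,[X_j,Y_j]\,,
\]
where the polynomial fields $X_j,Y_j$ have zero divergence and zero curl, and the smooth functions $c_j$ have compact support in $(0,\ell)$. Take $\chi\in C_c^\infty(0,\ell)$ equal to $1$ on these supports, and define
\begin{align*}
P(s,t,y)&:=\sum_{j=1}^m\sqrt{2j}\,\big(c_j(s)\cos(jt)\,X_j(y)+\chi(s)\sin(jt)\,Y_j(y)\big)\,,\\
P_1(s,t,y)&:=\sum_{j=1}^m\sqrt{2/j}\,\big(c_j(s)\sin(jt)\,X_j(y)-\chi(s)\cos(jt)\,Y_j(y)\big)\,.
\end{align*}
Then $\pd_tP_1=P$, and the mean value in $t$ of $(D_yP)P_1$ is
\[
\sum_{j=1}^mc_j\,(DY_j\,X_j-DX_j\,Y_j)=i\nabla\widetilde H_s\,.
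\]
Hence $P_2:=\int_0^t\big((D_yP)P_1-i\nabla\widetilde H_s\big)\,dt$ is periodic in $t$.

For large $\nu$, consider the equation
\begin{equation}\label{osc}
\frac{dy}{ds}=V^0(y)+\nu P(s,\nu^2s,y)\,.
\end{equation}
Its right hand side has divergence $0$ and curl $\la$ in the whole plane. We substitute
\[
y=x+\nu^{-1}P_1(s,\nu^2s,x)+\nu^{-2}P_2(s,\nu^2s,x)\,.
\]
The two sides of~\eqref{osc} become, with all fields evaluated at $x$,
\begin{gather*}
\big(I+O(\nu^{-1})\big)\frac{dx}{ds}+\nu P+(D_yP)P_1-i\nabla\widetilde H_s+O(\nu^{-1})\,,\\
V^0+\nu P+(D_yP)P_1+O(\nu^{-1})\,.
\end{gather*}
So $dx/ds=V^0+i\nabla\widetilde H_s+O(\nu^{-1})$, where the error is bounded on compact sets together with its $x$-derivatives of any order. We now let the degree of $\widetilde H_s$ tend to infinity, choosing $\nu$ large enough for each degree. By Gronwall's inequality, the flows $\hat\phi_s$ of~\eqref{osc} are defined on $\DD$ for $0\le s\le\ell$ and converge to $\Phi_s$ in $C^\infty(\DD)$, uniformly in $s$.

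The domains $\hat\phi_s(D)$ and their holes have constant area. By Stokes' theorem, the circulation of the right hand side of~\eqref{osc} around the $j$th hole is $\la A_j$. Hence this field is precisely the solution $V_s$ of~\eqref{V} for these domains.

It remains to close up the family. Fix $s_1<\ell$ such that $\chi=0$ and $\Psi_s=\Psi_\ell$ on $[s_1,\ell]$. On this interval $\hat\phi_s=\e^{i\la s/2}\hat\Psi$, where $\hat\Psi$ does not depend on $s$ and tends to $\Psi_\ell$. Take a smooth function $b$ with $b=0$ on $[0,s_1]$ and $b=1$ near $\ell$, and put
\[
E_s:=(1-b(s))\,\hat\phi_s+b(s)\,\Phi_s\,,\qquad D_s:=E_s(D)\,.
\]
Far enough along the sequence, the maps $E_s$ are embeddings. We have $D_s=\e^{i\la s/2}D$ near $s=0$ and $\e^{i\vt}D_s=\e^{i\la(s-\ell)/2}D$ near $s=\ell$, so the family extends to a profile. Its transport is $E_s\circ\eta_s$, where $\eta_s$ is the flow on $D$ of the field
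\[
(DE_s)^{-1}\big(V_s\circ E_s-\pd_sE_s\big)\,.
\]
This field vanishes for $s\le s_1$. On $[s_1,\ell]\times D$ the maps $E_s$ converge, with all their derivatives in both variables, to $\Phi_s$. The domains $\Phi_s(D)$ rotate rigidly on this interval, and for them the solution of~\eqref{V} is $V^0$. Since the solution of~\eqref{V} depends continuously on the domain and the data, the above field tends to zero in $C^\infty$. Thus $\eta_s\to\id$, and the transports converge to $\Phi_s$.

If there are parameters, the fields $X_j,Y_j$, the cutoff functions and $\nu$ can be chosen independent of them, while the $c_j$ depend smoothly on them. This gives the last assertion.

\section{Proof of Lemma~\ref{L.model}}\label{S.model}

Since $A\equiv I$ modulo $2$, this matrix induces a diffeomorphism of $S$ that fixes each puncture. The equation $Ax=-x$ has $\det(A+I)=8$ solutions in $\RR^2/\ZZ^2$, four of which are the punctures. The other four project to two hyperbolic fixed points $q_1,q_2\in S$.

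In case (I) we slow down the map near three of the punctures. Take a small $r_0>0$ and a smooth nondecreasing function $\rho$ on $(0,\infty)$ with $\rho(t)=(t/r_0^2)^{1/3}$ near $0$ and $\rho(t)=1$ for $t\ge r_0^2$. In flat coordinates centered at each of these punctures we put $\psi(x):=\rho(|x|^2)$, and we set $\psi:=1$ elsewhere. In case (II) we let $\psi\equiv1$. Near each of the four punctures, we replace $A$ by the time-$\mu$ map of
\begin{equation}\label{slow}
\dot x_1=\psi\,x_1\,,\qquad\dot x_2=-\psi\,x_2\,.
\end{equation}
This map commutes with $x\mapsto-x$ and equals $A$ for $|x|\ge\e^\mu r_0$. We thus obtain a diffeomorphism $F$ of $S$, which agrees with $A$ near $q_1$ and $q_2$. It preserves the area form $\omega:=\psi^{-1}dx_1\wedge dx_2$, for which \eqref{slow} is Hamiltonian with Hamiltonian $H=x_1x_2$.

Let us compactify $S$. Near a puncture we write $x=r\e^{i\theta}$ and introduce
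\[
J:=\int_0^r\frac{r\,dr}\psi\,,\qquad\varphi:=2\theta\in\RR/2\pi\ZZ\,,
\]
so that $\omega=\frac12dJ\wedge d\varphi$ and $H=\frac12r^2\sin\varphi$. If the puncture has not been slowed down, we add the boundary circle $\{J=0\}$. Here $H=J\sin\varphi$, so the flow is smooth up to this circle and preserves it. If it has been slowed down, we add one point and use the chart $w:=J^{1/2}\e^{i\varphi}$, in which $\omega$ is the standard area form. Near this point $|w|$ is a constant multiple of $r^{2/3}$, and hence of $\psi$, and
\[
H=\text{const}\cdot|w|^2\operatorname{Im}w\,.
\]
Since this is a homogeneous cubic polynomial, $F$ is smooth at the added point and satisfies~\eqref{jet}.

We have obtained a compact surface $D$, with the set $Z$ of added points, which is a disk in case (I) and a disk with three holes in case (II). In the latter case we fill the holes with disks, extend $\omega$ and $H$ smoothly to them, and extend $F$ as the time-$\mu$ map of $H$. By Moser's theorem, the resulting disk can be identified with $\DD$ so that $\omega$ is a constant multiple of the Euclidean area.

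Next we check~\eqref{cone} for $F$. Near a puncture, the variational equation of~\eqref{slow} is
\[
\dot\xi_1=\psi\,\xi_1+2\rho'\,(x\cdot\xi)\,x_1\,,\qquad\dot\xi_2=-\psi\,\xi_2-2\rho'\,(x\cdot\xi)\,x_2\,,
\]
where $\rho'=\rho'(|x|^2)$ is to be read as $0$ if there is no slowing down. Therefore
\[
\frac d{dt}Q_1(\xi)=2\psi|\xi|^2+4\rho'\,(x\cdot\xi)^2\ge2\psi|\xi|^2\,.
\]
As $t\rho'(t)\le C\rho(t)$, we also have $|\dot\xi|\le C\psi|\xi|$. It follows that $\frac d{dt}Q_\si(\xi)\ge\psi|\xi|^2$ for $\si\in\{\si_0,1\}$, provided that $\si_0$ is close to $1$. During the time $\mu$, both $\psi$ and $|\xi|$ change by bounded factors. Hence, for some $c>0$,
\begin{equation}\label{coneF}
Q_\si(DF\,\xi)-Q_\si(\xi)\ge2c\,\psi(x)|\xi|^2\,,\qquad|DF\,\xi|\le C|\xi|\,,\qquad\psi\circ F\le C\psi\,.
\end{equation}
Away from the punctures $DF=A$ and $\psi=1$, so~\eqref{coneF} holds in all of $S$.

Now let $f=g\circ F$ satisfy~\eqref{jet}, where the diffeomorphism $g$ of $D$ is $\de$-close to the identity in $C^2$. We claim that in flat coordinates
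\begin{equation}\label{Dg}
|Dg-I|\le C\de\,\psi\,.
\end{equation}
This is clear on compact subsets of $S$. Near a puncture, it suffices to show that in the coordinates $(\log r,\theta)$ the displacement $k$ of $g$ satisfies $|k|+|Dk|\le C\de\psi$. Indeed, regarding $k$ as a complex function we have $g(x)=x\e^k$, whose differential is $\e^k(dx+x\,dk)$.

Near a boundary circle, $g$ preserves $\{J=0\}$, so
\[
g(J,\varphi)=\big(J(1+m_1),\,\varphi+m_2\big)\,,\qquad\|m_1\|_{C^1}+\|m_2\|_{C^1}\le C\de\,.
\]
The bound on $k$ follows because $(\log J,\varphi)$ is an affine function of $(\log r,\theta)$. Near a point of $Z$, condition~\eqref{jet} gives $|g(w)-w|\le C\de|w|^2$ and $|Dg(w)-I|\le C\de|w|$. Thus
\[
g(w)=w\,(1+m)\,,\qquad|m|+|w|\,|Dm|\le C\de|w|\le C\de\psi\,.
\]
Again the bound follows, as $\log w$ is an affine function of $(\log r,\theta)$. This proves~\eqref{Dg}.

By~\eqref{Dg} and the last two bounds in~\eqref{coneF},
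\[
\big|Q_\si(Df\,\xi)-Q_\si(DF\,\xi)\big|\le C\de\,\psi(x)|\xi|^2\,.
\]
For small $\de$, the first bound in~\eqref{coneF} then yields~\eqref{cone}.

\section{Proof of Theorem~\ref{T.ergodic}}\label{S.ergodic}

By capping the boundary circles and applying Moser's theorem, we can regard $D$ as an invariant domain of an area-preserving diffeomorphism of the sphere. Hence Pesin theory applies to $f$ and to its suspensions. The open set $U$ is invariant and has full measure in $D$. On its compact subsets, the flat norm is comparable to the norm of a smooth metric on the sphere.

If $\xi\in T_xU$ and $Q_1(\xi)>0$, then~\eqref{cone} and the inequality $Q_1(\xi)\le|\xi|^2$ give
\[
|Df^n\xi|^2\ge Q_1(Df^n\xi)\ge Q_1(\xi)\prod_{k=0}^{n-1}\big(1+c\,\psi(f^kx)\big)\,.
\]
The Birkhoff averages of the positive function $\log(1+c\psi)$ have a positive limit almost everywhere. Evaluating at the times when the orbit returns close to $x$, we find that the top Lyapunov exponent is positive almost everywhere. The other exponent is negative because $f$ preserves an area form.

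We will use the following facts from Pesin theory~\cite{Pe77,PS89,BP07}.
\begin{enumerate}
\item[(P1)] Each point $x$ of an invariant set of full measure has a stable manifold $W^s(x)$ and an unstable manifold $W^u(x)$. They are immersed lines, which depend measurably and equivariantly on $x$. Their compact arcs, and the vectors tangent to them, contract exponentially under forward and backward iteration, respectively.
\item[(P2)] (Absolute continuity.) A null set meets $W^u(x)$ in a set of zero length for almost every $x$. Given a subset of zero length of a smooth curve, the points $y$ such that $W^s(y)$ crosses the curve transversally at a point of this subset form a null set.
\item[(P3)] Consider a smooth flow on a closed manifold that preserves a smooth volume, and an ergodic component of positive measure on which all the exponents transverse to the flow are nonzero. If the flow is weakly mixing on this component, then it is Bernoulli there (\cite[Section 9]{Pe77}; see also~\cite{OW98}).
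\end{enumerate}

We abbreviate $q_j:=q_j(f)$. The geometric input is the next lemma.

\begin{lemma}\label{L.cross}
There is an invariant set of full measure $\Lambda\subset U$, containing $q_1$ and $q_2$, such that $W^u(x)$ meets $W^s(y)$ for all $x,y\in\Lambda$. All these intersections are transverse.
\end{lemma}

\begin{proof}
Let $x\in U$ be one of the $q_j$, or a point as in (P1) that is recurrent in both time directions. The complement of $U$ is closed and invariant, so none of its points is asymptotic to $x$. Hence $W^u(x)$ and $W^s(x)$ are contained in $U$.

Let $\xi\ne0$ be tangent to $W^u(x)$. If $Q_{\si_0}(\xi)\le0$, then by~\eqref{cone} the sequence $Q_{\si_0}(Df^{-n}\xi)$, $n\ge1$, is negative and decreasing. So $|Df^{-n}\xi|$ is bounded away from zero, which contradicts (P1) at the times when $f^{-n}x$ returns close to $x$. Therefore $Q_{\si_0}>0$, and in particular $Q_1>0$, on the nonzero vectors tangent to $W^u(x)$. In the same way, $Q_1<0$ on those tangent to $W^s(x)$. This proves transversality.

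Measure arcs of $W^u(x)$ with the length element $Q_1^{1/2}$, and let $l(x)\in(0,\infty]$ be the length of the shorter of the two branches of $W^u(x)$ issuing from $x$. By~\eqref{cone} we have $l(fx)\ge l(x)$, with strict inequality when $l(x)$ is finite. Since $\arctan l$ and $\arctan(l\circ f)$ have the same integral, $l=\infty$ almost everywhere. Likewise $l(q_j)=\infty$, because $q_j$ is fixed. The same reasoning applies to the stable manifolds, with the length element $(-Q_1)^{1/2}$. Let $\Lambda$ be the set of those points $x$ for which all four branches have infinite length.

If $x\in\Lambda$, the coordinate $x_1$ is monotone along a lift of $W^u(x)$ to $\RR^2\setminus\frac12\ZZ^2$, and it is unbounded in both directions because $Q_1^{1/2}\le|dx_1|$. So the lift is a graph $x_2=g_u(x_1)$ over the whole axis, with $|g_u'|<\si_0^{1/2}$. Similarly, for $y\in\Lambda$ a lift of $W^s(y)$ is an entire graph $x_1=g_s(x_2)$ with $|g_s'|<1$. The map $g_s\circ g_u$ is a contraction of $\RR$, and its fixed point gives an intersection.
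\end{proof}

Both ergodicity and weak mixing will follow from the study of one cohomological equation.

\begin{lemma}\label{L.cohom}
Let $\tau$ be a smooth real function on $D$, and let $h$ be a measurable function with $|h|=1$ such that $h\circ f=\e^{i\tau}h$ almost everywhere. Then $\tau(q_1)$ and $\tau(q_2)$ belong to $2\pi\ZZ$. If $\tau=0$, then $h$ is constant almost everywhere.
\end{lemma}

\begin{proof}
By Lusin's theorem, $h$ is continuous on each set of an increasing sequence of compact sets $K_m$ whose union has full measure. By Birkhoff's theorem, the forward and backward frequencies with which almost every orbit visits $K_m$ tend to $1$ as $m\to\infty$. Let $G\subset\Lambda$ be an invariant set of full measure on which this is true and on which the equation for $h$ holds.

If $y,y'\in G$ lie on the same stable manifold, then for some $m$ there are infinitely many $n$ with $f^ny,f^ny'\in K_m$. Along these times $h(f^ny')/h(f^ny)\to1$, so
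\begin{equation}\label{leaf}
h(y')=h(y)\,\exp\bigg(i\sum_{n=0}^\infty\big(\tau(f^ny)-\tau(f^ny')\big)\bigg)\,.
\end{equation}
The series converges uniformly for $y'$ in compact arcs of $W^s(y)$. Thus $h$ agrees on $G\cap W^s(y)$ with a continuous function on this immersed line. The same is true of the unstable manifolds.

By (P2), we can fix $x\in G$ such that $W^u(x)\setminus G$ has zero length. Applying (P2) to each curve $f^nW^u(x)$, we see that almost every $y\in G$ satisfies
\begin{equation}\label{good}
f^nW^u(x)\cap W^s(y)\subset G\qquad\text{for all }n\ge0\,.
\end{equation}
If $\tau=0$, then~\eqref{leaf} and its unstable counterpart, evaluated at a point of $W^u(x)\cap W^s(y)$, give $h(y)=h(x)$. This proves the last assertion.

In general, fix $y\in G$ as in~\eqref{good} and let $q$ be $q_1$ or $q_2$. By Lemma~\ref{L.cross} there are transverse intersection points $x_*\in W^u(x)\cap W^s(q)$ and $y_*\in W^u(q)\cap W^s(y)$. For all large $n$, the inclination lemma provides $x_n\in W^u(x)$ with $f^nx_n\in W^s(y)$, such that $x_n\to x_*$ and $f^nx_n\to y_*$ along the respective curves. Apart from a bounded number of iterates at each end, this orbit segment stays in a small neighborhood of $q$. Consequently
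\[
\operatorname{dist}(f^kx_n,q)\le C\theta^{\min(k,n-k)}\,,\qquad0\le k\le n\,,
\]
for some $\theta<1$. Splitting the sum at $k=n/2$ and using dominated convergence, we infer that
\[
\Sigma_n:=\sum_{k=0}^{n-1}\big(\tau(f^kx_n)-\tau(q)\big)
\]
has a limit. By~\eqref{good}, the points $x_n$ and $f^nx_n$ belong to $G$, so $h(x_n)$ and $h(f^nx_n)$ converge too. Hence the sequence
\[
\e^{in\tau(q)}=\e^{-i\Sigma_n}\,h(f^nx_n)/h(x_n)
\]
is convergent, which forces $\e^{i\tau(q)}=1$.
\end{proof}

We can now finish the proof of Theorem~\ref{T.ergodic}. Applying the lemma with $\tau=0$ to the function that equals $1$ on an invariant set and $-1$ on its complement, we find that $f$ is ergodic. Its suspension with roof $T$ is then ergodic as well. An eigenfunction of this flow with frequency $\omega\in\RR$ has constant modulus, and yields a measurable function $h$ on $D$ with $|h|=1$ and $h\circ f=\e^{i\omega T}h$. By the lemma, $\omega T(q_1)$ and $\omega T(q_2)$ lie in $2\pi\ZZ$. If $T(q_1)/T(q_2)$ is irrational, this implies $\omega=0$. So the flow is weakly mixing, and it is Bernoulli by (P3).

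\section{Applications and examples}\label{S.examples}

We close with three consequences of the construction and a comment on the problem in the whole space.

\begin{example}
Theorems~\ref{T.thin} and~\ref{T.approx} show that any area-preserving diffeomorphism of $\DD$ can be approximated, in any $C^r$ norm, by the return map of a Beltrami field in a tube around a given knot, with a given constant $\la$. In contrast with the universality theorem of~\cite{BFP23}, the tube is exactly invariant and the map is the first return to an entire cross section. This is what allows us to control a set of full measure.
\end{example}

\begin{example}
Take $\la=0$ in Theorem~\ref{T.main}. The extension of $u$ by zero is divergence-free in $\RR^3$, and its curl is the surface current $u\wedge\bn$ on $\pd\Om$. Hence there is an analytic steady current on an analytic torus, of any knot type, whose magnetic field is Bernoulli in the enclosed vacuum region. In particular, this region contains no closed flux surface, since such a surface would bound an invariant set of intermediate volume.
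\end{example}

\begin{example}
Enciso, Kepplinger and Peralta-Salas~\cite{EKP25} used Anosov flows to find isolated steady solutions on certain Riemannian manifolds. Their idea, combined with Theorem~\ref{T.stable}, gives a Euclidean solution near which the steady states depend on finitely many parameters. Let $v$ be a smooth steady Euler flow in the domain of that theorem, and suppose that it is $C^2$-close to $u$. Since $v$ is ergodic, its continuous first integrals are constant. Thus $v\wedge\rot v=0$, and as $v$ has no zeros we can write $\rot v=\la'v$ for a function $\la'$. Taking the divergence, we see that $\la'$ is a first integral, so it is a constant close to $\la$. By Lemma~\ref{L.exist}, the field $v$ is determined by five numbers: the constant $\la'$ and its four fluxes.
\end{example}

\begin{remark}\label{R.global}
The field of Theorem~\ref{T.main} extends analytically to a neighborhood of $\overline\Om$, whose complement is connected. For $\la\ne0$, the approximation theorem of~\cite{EP12} shows that it is a limit in $C^r(\overline\Om)$ of solutions of $\rot u=\la u$ in $\RR^3$. These global fields follow the Bernoulli flow for arbitrarily long times. However, the invariant torus $\pd\Om$ need not persist, and our argument does not show that they have positive entropy with respect to the volume.
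\end{remark}

\end{document}
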